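# Approximate Text-to-Pattern Distances in a Stream in Polylogarithmic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a streaming algorithm that reports a $(1\pm\varepsilon)$-approximation of the Hamming distance between a preprocessed pattern of length $m$ and every window of a text. It uses $\tilde O(\varepsilon^{-2})$ bits, including everything it retains about the pattern, and $\tilde O(\varepsilon^{-2})$ worst-case time per symbol. For constant $\varepsilon$, the best previous space bound was $m^{2/5+o(1)}$. The new bound is optimal up to logarithmic factors for every $\varepsilon\ge m^{-1/2}$. The same bounds hold for $\ell_p$ distances with $0<p\le2$, which is exactly the range in which polylogarithmic space is possible.

## 1. Introduction

### The problem

A pattern $P$ of length $m\ge2$ over the alphabet $\{0,\dots,U-1\}$ is preprocessed and then discarded. A text $T$ of length $n\ge m$, fixed independently of the algorithm's random bits, arrives one symbol at a time. Immediately after reading $T(s+m-1)$, the algorithm must estimate the distance $d(s)$ between $P$ and $T[s,s+m)$ with error at most $\varepsilon d(s)$, where $0<\varepsilon\le1/2$. All retained information about the pattern, and all retained random bits, count as space. This is the model of [CGK+20, Uzn26].

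Throughout, $N$ is an upper bound on $n$, $U$ and $1/\varepsilon$, and $\tilde O$ hides factors $\log^{O(1)}N$. Preprocessing may take $N^{O(1)}$ time. "With high probability" means with probability $1-N^{-C}$ for any prescribed constant $C$.

### Previous results

Porat and Porat [PP09] showed that exact occurrences can be found in polylogarithmic space. Clifford, Kociumaka and Porat [CKP19] compute all Hamming distances up to $k$ exactly in $\tilde O(k)$ space, which is optimal up to logarithmic factors. Large distances can therefore be handled in small space only approximately.

A single Hamming distance can be approximated with a sketch of $\tilde O(\varepsilon^{-2})$ bits. For pattern matching, however, all known space bounds have been polynomial in $m$ or in the distance threshold.

| Source | Space | Time per symbol |
|---|---|---|
| Clifford, Starikovskaya [CS16] | $\tilde O(\varepsilon^{-5}\sqrt m)$ | $\tilde O(\varepsilon^{-4})$ |
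| Starikovskaya, Svagerka, Uznański [SSU20] | $\tilde O(\varepsilon^{-2}\sqrt m)$ | $\tilde O(\varepsilon^{-2})$ |
| Chan, Golan, Kociumaka, Kopelowitz, Porat [CGK+20] | $\tilde O(\varepsilon^{-3/2}\sqrt m)$, or $\tilde O(\varepsilon^{-2}\sqrt k)$ for distances up to $k$ | $\tilde O(\varepsilon^{-3})$ |
| Uznański [Uzn26] | $\min\{\varepsilon^{-8/5}m^{2/5},\ \varepsilon^{-1}m^{1/2}\}\cdot m^{o(1)}$ | $\varepsilon^{-2}m^{o(1)}$ |
| **This paper** | $\tilde O(\varepsilon^{-2})$ | $\tilde O(\varepsilon^{-2})$ |

For $\ell_p$ distances with $0<p\le2$ and constant $\varepsilon$, [SSU20] gives space $\tilde O(\sqrt m)$. The bounds of [Uzn26] extend to $\ell_1$.

### New results

**Theorem 1.** *Let $d$ be the Hamming distance, or the distance $\sum_i|x_i-y_i|^p$ for a fixed $0<p\le2$. There is a streaming algorithm that uses $\tilde O(\varepsilon^{-2})$ bits and $\tilde O(\varepsilon^{-2})$ worst-case time per symbol and, with high probability, reports every $d(s)$ with error at most $\varepsilon d(s)$.*

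Theorem 1 has the following consequences, proved in Section 6.

- The space complexity of the problem is $\tilde\Theta(\min\{m,\varepsilon^{-2}\})$.
- The space complexity of approximating the Hamming distances up to a threshold $k\le m$ is $\tilde\Theta(\min\{k,\varepsilon^{-2}\})$.
- For constant $\varepsilon$, streaming $\ell_p$ matching is possible in polylogarithmic space if and only if $p\le2$.
- In the one-way communication problem of [CS16], three players hold the pattern and the two halves of the text. It can be solved with $\tilde O(\varepsilon^{-2})$ bits, whereas the protocol in [CS16] uses $\tilde O(\varepsilon^{-2}\sqrt m)$.

### Method

A linear sketch estimates the distance at one alignment that is known in advance. Sampling Fourier coefficients handles all alignments at once, but its error scales with the norms of the signals being correlated. Applied to the pattern itself, as in [Uzn26], it needs polynomial space once the distance is polynomially smaller than $m$.

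For distances around $k$, we apply Fourier sampling only to signals of squared norm $\tilde O(k)$. They are of two kinds.

- A *record* is the difference between a piece of the text and one of a few fixed pieces of the pattern.
- An *atom* is the difference between a prefix of the pattern and its shift by an approximate period.

At any time, we store sketches of polylogarithmically many records and atoms. For each relevant alignment, the difference between text and pattern is **exactly** a sum of polylogarithmically many shifted, truncated copies of them. We expand the squared norm of this sum and estimate each inner product. Because the representation is exact, estimation errors never accumulate.

Two structural facts make this possible. All short approximate periods are small integer combinations of $O(\log m)$ of them (Lemma 5). Moreover, as the prefix grows, approximate periods can break badly only $O(\log^2m)$ times (Lemma 6).

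Several ingredients come from earlier work. Filtering through growing prefixes is due to [PP09]. Describing overlapping occurrences through a reference occurrence and logarithmically many approximate periods is the idea behind the encoding in [CKP19]. Sampling frequencies by energy appears in [CM11, Uzn26], and we combine it with the sketch of [AMS99]. Maximal dissociated sets are a standard tool in additive combinatorics [TV06]. The decoder in Lemma 5 follows ideas of [Bab86, LLS90].

## 2. Notation

We first prove a version of the theorem for vector-valued symbols.

**Theorem 2.** *Suppose the symbols are vectors in $\{-U,\dots,U\}^D$, where $D\le N$, each given as a list of at most $g$ nonzero coordinates. Let*
$$d(s)=\sum_{0\le x<m}\|T(s+x)-P(x)\|_2^2 .$$
*With high probability, every $d(s)$ can be reported with error at most $\varepsilon d(s)$, using $\tilde O(\varepsilon^{-2})$ bits besides the current symbol and $\tilde O(g\varepsilon^{-2})$ worst-case time per symbol.*

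Intervals of positions consist of integers. A *signal* is a finitely supported function $X:\mathbb Z\to\mathbb Z^D$, with coordinates $X_c$. We write
$$\langle X,Y\rangle=\sum_{x,c}X_c(x)Y_c(x),\qquad \|X\|^2=\langle X,X\rangle,\qquad (S^oX)(x)=X(x-o).$$
The signal $\mathbf 1_IX$ equals $X$ on $I$ and is zero elsewhere.

For $0\le b\le m$, the *residual* of the length-$b$ prefix at position $s$ is
$$R_{s,b}=\mathbf 1_{[s,s+b)}(T-S^sP),\qquad d_b(s)=\|R_{s,b}\|^2 .$$
For an integer $p\ge0$, the *defect* of $p$ in that prefix is
$$G_{b,p}=\mathbf 1_{[0,b-p)}(S^{-p}P-P),\qquad \pi_b(p)=\|G_{b,p}\| .$$
Thus $p$ is an approximate period of the prefix when $\pi_b(p)$ is small. Both $d_b(s)$ and $\pi_b(p)$ are nondecreasing in $b$, and $d_m=d$.

Changing the alignment adds a defect. For $t\le s\le x<t+b$,
$$T(x)-P(x-s)=\bigl(T(x)-P(x-t)\bigr)+(S^sG_{b,s-t})(x).\tag{1}$$

Finally, set $\lambda=2\lceil\log_2m\rceil+2$.

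## 3. A sketch for truncated correlations

In the next lemma, the interval and the shift are chosen after the sketch has been computed.

**Lemma 3.** *Let $\mathcal G$ be a family of signals supported on $[0,m)$, and let $0<\delta<1$. Assume that $|\mathcal G|$, $1/\delta$ and all signal entries are bounded by $N^{O(1)}$. In $N^{O(1)}$ time one can draw a linear map $\mathrm{sk}$ and auxiliary data with the following property.*

*For each fixed signal $X$ supported on $[0,m)$, with high probability, $\mathrm{sk}(X)$ and the auxiliary data yield, for all intervals $I$, all $o\in\mathbb Z$ and all $G\in\mathcal G$:*

*(a) an estimate of $\|\mathbf 1_IX\|^2$ with error at most $\delta\|X\|^2$;*

*(b) an estimate of $\langle\mathbf 1_IX,S^oG\rangle$ with error at most $\delta\|X\|\|G\|$.*

*The description of $\mathrm{sk}$, the auxiliary data and a sketch each take $\tilde O((1+|\mathcal G|)\delta^{-2})$ bits. The same bound holds for the time to answer a query or to add a number to one entry $X_c(x)$.*

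**Proof.** Let $\omega=e^{2\pi\mathrm i/m}$ and $\hat X_c(\xi)=m^{-1/2}\sum_xX_c(x)\omega^{-\xi x}$ for $\xi\in\mathbb Z_m$.

*Replacing the interval by a random frequency.* We may assume $I\subseteq[0,m)$. On $[0,m)$,
$$\mathbf 1_I(x)=\sum_{\eta\in\mathbb Z_m}\kappa_I(\eta)\omega^{\eta x},\qquad \kappa_I(\eta)=\frac1m\sum_{y\in I}\omega^{-\eta y}.$$
Let $|\eta|$ be the distance from $\eta$ to $m\mathbb Z$. We have $|\kappa_I(0)|\le1$. For $\eta\neq0$, summing the geometric series gives a closed form for $\kappa_I(\eta)$ and the bound
$$|\kappa_I(\eta)|\le\frac1{m|\sin(\pi\eta/m)|}\le\frac1{2|\eta|}.$$
Hence $|\kappa_I(\eta)|\le1/(1+|\eta|)$ for every $I$ and $\eta$.

Choose a distribution $\mu$ on $\mathbb Z_m$ with $\mu(\eta)\ge1/(H(1+|\eta|))$, where $H=O(\log m)$. Put $\beta_I=\kappa_I/\mu$. Then
$$|\beta_I(\eta)|\le H,\qquad \mathbb E_{\eta\sim\mu}\bigl[\beta_I(\eta)\omega^{\eta x}\bigr]=\mathbf 1_I(x)\quad(0\le x<m).\tag{2}$$

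*One sample for (a).* Draw $\eta\sim\mu$ and, independently, four-wise independent uniform signs $\sigma(x,c)$. The sketch contains the two counters
$$A=\sum_{x,c}\sigma(x,c)X_c(x),\qquad A'=\sum_{x,c}\sigma(x,c)\omega^{\eta x}X_c(x).$$
Let $Z=\beta_I(\eta)AA'$. Averaging $AA'$ over the signs gives $\sum_{x,c}\omega^{\eta x}X_c(x)^2$, so $\mathbb EZ=\|\mathbf 1_IX\|^2$ by (2). Four-wise independence bounds both $\mathbb E|A|^4$ and $\mathbb E|A'|^4$ by $3\|X\|^4$. By Cauchy–Schwarz, $\mathbb E|Z|^2\le3H^2\|X\|^4$.

*One sample for (b).* If $G=0$, answer $0$. Otherwise choose an everywhere positive distribution $\nu$ on pairs $(\xi,c)$ with
$$\nu(\xi,c)\ge\frac{|\hat G_c(\xi)|^2}{2\|G\|^2}.$$
It exists by Parseval's identity. Draw $(\xi,c)\sim\nu$ and $\eta\sim\mu$ independently. The auxiliary data contain $\xi$, $c$, $\eta$ and $\overline{\hat G_c(\xi)}/\nu(\xi,c)$. The sketch contains the counter $\hat X_c(\xi-\eta)$.

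Given a query, replace $I$ by $I\cap[0,m)\cap[o,o+m)$. This does not change the answer, and now $G(x-o)=G((x-o)\bmod m)$ for $x\in I$. Let
$$Z=\beta_I(\eta)\,\omega^{\xi o}\,\hat X_c(\xi-\eta)\,\overline{\hat G_c(\xi)}\,/\,\nu(\xi,c).$$
By Parseval's identity,
$$\mathbb E[Z\mid\eta]=\beta_I(\eta)\sum_{x,c}\omega^{\eta x}X_c(x)\,G_c((x-o)\bmod m).$$
So $\mathbb EZ=\langle\mathbf 1_IX,S^oG\rangle$ by (2). Moreover,
$$\mathbb E\bigl[|Z|^2\mid\eta\bigr]\le H^2\sum_{\xi,c}|\hat X_c(\xi-\eta)|^2\,\frac{|\hat G_c(\xi)|^2}{\nu(\xi,c)}\le2H^2\|X\|^2\|G\|^2 .$$

*Amplification.* For (a), and for each $G$ in (b), take the median of $O(\log N)$ independent means, each of $O(H^2\delta^{-2})$ independent copies of $\operatorname{Re}Z$. By Chebyshev's and Chernoff's inequalities, each query is answered within half of the allowed error with high probability. There are only $N^{O(1)}$ distinct nontrivial queries, so a union bound covers them all.

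*Precision.* The inequalities defining $\mu$ and $\nu$ leave constant-factor slack. We can therefore take all probabilities to be positive multiples of $2^{-O(\log N)}$ and sample them exactly. All numbers above then have magnitude $N^{O(1)}$.

Round the stored constants, the query coefficients and the entries of the sketch matrix to $O(\log N)$ bits, and maintain the counters exactly. The map stays linear, each matrix entry is computable in $\tilde O(1)$ time, and each estimate changes by at most $\delta/2$. This is within the remaining allowance, because nonzero signals have norm at least $1$ and $X=0$ gives the estimate $0$ exactly. ∎

## 4. The structure of approximate periods

The first lemma turns an integer relation between shifts into an exact relation between their defects.

**Lemma 4.** *Let $0\le p\le b/4$ and $1\le q_1,\dots,q_r\le b/4$, and suppose that $p=\sum_iz_iq_i$ with $z\in\mathbb Z^r$. Then $G_{b,p}$ is a sum of at most $2\|z\|_1$ terms $\pm\mathbf 1_IS^oG_{b,q_i}$, where each $I$ is an interval. The terms can be listed from $b,q,z$ alone in $\tilde O(r+\|z\|_1)$ time. In particular,*
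$$\pi_b(p)\le2\|z\|_1\max_i\pi_b(q_i).$$

**Proof.** Regard $z$ as a collection of $|z_i|$ steps of size $\operatorname{sign}(z_i)q_i$ for each $i$. Starting from $0$, order the steps as follows. If the current sum is at most $b/4$ and a positive step remains, take it. Otherwise take a negative step. A negative step must remain whenever the current sum exceeds $b/4$, because the final sum is $p\le b/4$.

A positive step ends at or below $b/2$. A negative step ends at or above $0$, since either it starts above $b/4$ or all remaining steps are negative and lead to $p\ge0$. So the partial sums $w_0=0,w_1,\dots,w_{\|z\|_1}=p$ lie in $[0,b/2]$.

For $0\le y<b/2$, write
$$G_{b,p}(y)=\sum_j\bigl(P(y+w_j)-P(y+w_{j-1})\bigr).$$
For $b/2\le y<b-p$, write
$$G_{b,p}(y)=\sum_j\bigl(P(y+p-w_{j-1})-P(y+p-w_j)\bigr).$$
In both cases every argument of $P$ lies in $[0,b)$. On its range of $y$, each summand is therefore a signed shift of some $G_{b,q_i}$. ∎

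We use the following pigeonhole fact twice.

**(P)** *Any $\lambda$ integers $p_1,\dots,p_\lambda\in[1,m]$, not necessarily distinct, satisfy $\sum_iz_ip_i=0$ for some nonzero $z\in\{-1,0,1\}^\lambda$.*

Indeed, $\lambda\le2m$ gives $2^\lambda\ge4m^2>\lambda m+1$, so two different index sets have the same sum.

**Lemma 5.** *Given $B\subseteq[0,m]$, one can compute in $m^{O(1)}$ time nonzero* generators *$q_1,\dots,q_r\in B$, with $r<\lambda$, and a deterministic* decoder *that uses $\lambda^{O(1)}$ space and time. On input $p\in[0,m]$, the decoder either rejects or returns $z\in\mathbb Z^r$ with $z\cdot q=p$ and $\|z\|_1\le\lambda^3$. It never rejects an element of $B$.*

**Proof.** Greedily choose a maximal set $\{q_1,\dots,q_r\}\subseteq B\setminus\{0\}$ that satisfies no nontrivial relation with coefficients in $\{-1,0,1\}$. By (P), $r<\lambda$. By maximality, every $p\in B$ equals $z^\circ\cdot q$ for some $z^\circ\in\{-1,0,1\}^r$. The construction takes polynomial time because $3^\lambda=m^{O(1)}$.

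Exhaustive search for $z^\circ$ is already a decoder with small space. The rest of the proof is needed only to make it fast. We may assume $r\ge2$.

*A lattice basis.* Let $\Lambda=\{z\in\mathbb Z^r:z\cdot q=0\}$. We construct a basis $v_1,\dots,v_{r-1}$ of $\Lambda$ and an index $0\le e\le r-1$ such that the Gram–Schmidt vectors satisfy
$$\|v_i^*\|\le2r^{3/2}\quad(i\le e),\qquad \|v_i^*\|>2\sqrt r\quad(i>e).\tag{3}$$

Let $\Gamma$ be the projection of $\Lambda$ orthogonal to the vectors chosen so far. While $\Gamma$ contains a nonzero vector of length at most $2r^{3/2}$, lift a shortest one to $\Lambda$ and append it. This produces $v_1,\dots,v_e$.

Now every nonzero vector of $\Gamma$ is longer than $2r^{3/2}$. Suppose $\Gamma\ne\{0\}$. Minkowski's theorem, applied to $\Gamma$ and to its dual, shows that the product of their shortest vector lengths is at most $r$. So a shortest dual vector $w$ has $\|w\|<1/(2\sqrt r)$. Since $w$ is primitive, some vector of $\Gamma$ has inner product $1$ with it. Make that vector the last basis vector. Its distance from $w^\perp$ is $1/\|w\|>2\sqrt r$. Recurse on $\Gamma\cap w^\perp$, whose nonzero vectors are still longer than $2r^{3/2}$. Lifting the resulting basis of $\Gamma$ to $\Lambda$ gives (3).

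These two phases are primal and dual Korkine–Zolotarev reduction. They take $2^{O(r)}\lambda^{O(1)}=m^{O(1)}$ time, because a shortest vector in rank $r$ can be found deterministically in $2^{O(r)}$ times polynomial time [MV13].

We have $\prod_i\|v_i^*\|=\det\Lambda\le\|q\|$, and $\prod_{i\le e}\|v_i^*\|\ge1$ by integrality. Together with (3), this gives $\|v_i^*\|\le\max\{2r^{3/2},\|q\|\}$ for all $i$. After size reduction, the basis therefore has entries of $O(\lambda)$ bits. The decoder stores this basis and $q$.

*Decoding.* Use the extended Euclidean algorithm to find $y\in\mathbb Z^r$ with $y\cdot q=p$, and reject if none exists. Subtract integer multiples of $v_{r-1},\dots,v_1$, in this order, to obtain $z\in y+\Lambda$ with $|\langle z,v_i^*\rangle|\le\|v_i^*\|^2/2$ for all $i$. This is Babai's nearest-plane procedure, which runs in time polynomial in $\lambda$. Return $z$ if $\|z\|_1\le\lambda^3$, and reject otherwise.

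Suppose $p\in B$, so that $z-z^\circ\in\Lambda$. If the last nonzero basis coefficient of $z-z^\circ$ had an index $i>e$, then
$$\|v_i^*\|^2\le|\langle z-z^\circ,v_i^*\rangle|\le\tfrac12\|v_i^*\|^2+\sqrt r\,\|v_i^*\|<\|v_i^*\|^2,$$
which is impossible. Hence $z$ and $z^\circ$ have the same component orthogonal to $v_1,\dots,v_e$. It follows that
$$\|z\|^2\le\|z^\circ\|^2+\tfrac14\sum_{i\le e}\|v_i^*\|^2\le r+(r-1)r^3\le r^4 .$$
Thus $\|z\|_1\le r^{5/2}\le\lambda^3$, and $p$ is not rejected. ∎

An approximate period of a prefix need not be an approximate period of a longer prefix. The next lemma cuts the pattern into few pieces within which no short period breaks badly.

**Lemma 6.** *For every $\rho>0$, one can partition $[0,m)$ in polynomial time into $M=O(\lambda^2)$ intervals, called* stages, *such that each stage $[a,b)$, of length $L=b-a$, satisfies:*

*(i) $L=1$ or $L\le a/8$;*

*(ii) if $0\le p<L$ and $\pi_a(p)\le3\rho$, then $\pi_b(p)\le6\lambda\rho$.*

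**Proof.** Build the stages from left to right. At position $a$, let
$$\bar L=\min\{m-a,\ \max\{1,\lfloor a/8\rfloor\}\},$$
and take the largest $L\le\bar L$ for which (ii) holds. The value $L=1$ always qualifies.

Call the stage *full* if $L=\bar L$. A full stage is the last one, or has $a<8$, or has $b\ge17a/16$. So there are $O(\lambda)$ full stages.

If a stage is not full, then (ii) fails for the length $L+1$. The stage therefore has a *witness* $p$ with
$$1\le p\le a/8,\qquad \pi_a(p)\le3\rho,\qquad \pi_{b+1}(p)>6\lambda\rho .$$

Suppose that $2\lambda$ non-full stages start in one range $[A,2A)$. Take every second one, obtaining stages $[a_i,b_i)$ with witnesses $p_i$ for $1\le i\le\lambda$. Then $b_i+1\le a_j$ whenever $i<j$.

Apply (P) to the witnesses, and let $i$ be the least index with a nonzero coefficient. Then $p_i$ is a $\{-1,0,1\}$-combination of the $p_j$ with $j>i$. Each of these satisfies
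$$\pi_{b_i+1}(p_j)\le\pi_{a_j}(p_j)\le3\rho .$$
All the witnesses are less than $A/4\le(b_i+1)/4$. Lemma 4 now gives $\pi_{b_i+1}(p_i)\le6\lambda\rho$, a contradiction.

So each of the $O(\lambda)$ ranges $[2^j,2^{j+1})$ contains the starts of fewer than $2\lambda$ non-full stages. ∎

## 5. The algorithm

*Time $u$* is the moment at which exactly $u$ text symbols have been read. We first handle one distance scale $k$. Put $\rho=\sqrt k$ and $\gamma=\varepsilon/3$.

**Proposition 7.** *For every $k>0$ there is an algorithm, within the resource bounds of Theorem 2, that at each time $s+m$ either rejects $s$ or accepts it and reports a number $\tilde d$. With high probability, the following hold for all $s$.*

- *If $d(s)\le k$, then $s$ is accepted.*
- *If $s$ is accepted, then $d(s)\le4k$ and $|\tilde d-d(s)|\le\gamma(d(s)+k)$.*

Sections 5.1–5.6 prove this proposition.

### 5.1 Preprocessing

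Compute the $M$ stages of Lemma 6. For a stage $[a,b)$ of length $L$, define
$$B=\{0\le p<L:\pi_a(p)\le3\rho\},\qquad h=\lfloor\log_2L\rfloor,\qquad L_j=\min\{2^{j+1},L\}\quad(0\le j\le h).$$
Thus $L_h=L$, $L_j=2^{j+1}$ for $j<h$, and $h+2\le\lambda$.

Apply Lemma 5 to $B$, and store the generators $q_i$ and the decoder. The signals $G_{b,q_i}$ are the *atoms* of the stage. By Lemma 6(ii), every atom has norm at most $6\lambda\rho$.

Let $\mathcal G$ consist of the atoms of all stages, so $|\mathcal G|\le M\lambda$. Draw one map $\mathrm{sk}$ from Lemma 3, for the family $\mathcal G$ and the accuracy
$$\delta=\frac{\gamma}{5000\,M^2\lambda^{10}} .$$
Store the sketch of every atom. For every stage and every $0\le j\le h$, also store the sketch of $P[b-L_j,b)$, translated to start at $0$. Then discard the pattern and the atoms themselves.

### 5.2 Records and expressions

For a stage $[a,b)$, a position $v\ge0$ and a level $0\le j\le h$, define the *record*
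$$E_{v,j}=\mathbf 1_{[v+b-L_j,\ v+b)}(T-S^vP).$$
Its sketch means the sketch of its translate in which position $v+b-L_j$ is moved to $0$. We compute this sketch by *opening* the record at time $v+b-L_j$: start from the negated sketch of $P[b-L_j,b)$, and add in the next $L_j$ text symbols as they arrive. The sketch is complete at time $v+b$.

Let $\mathcal E$ be the event that the guarantees of Lemma 3 hold for every atom and for every record that fits in the text, whether or not the algorithm opens it. These $N^{O(1)}$ signals depend only on $P$, $T$ and $k$. Hence $\mathcal E$ holds with high probability. On $\mathcal E$ every possible query is answered accurately, so the algorithm may choose its records and queries adaptively.

An *expression* is a formal sum of terms of two types:

- *record terms* $\mathbf 1_IE$, where $E$ is a record and the intervals $I$ of different record terms are disjoint;
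- *atom terms* $\pm\mathbf 1_IS^oG$, where $G\in\mathcal G$.

Each record term carries the position of its record and its own copy of the sketch. The *weight* of an expression is the sum, over its terms, of the untruncated norms $\|E\|$ and $\|G\|$. Restricting an expression to an interval gives an expression with no more terms and no greater weight.

**Lemma 8.** *Suppose an expression with $K$ terms and weight $W$ sums to $R$. On $\mathcal E$, at most $K^2$ sketch queries give an estimate of $\|R\|^2$ with error at most $\delta W^2$.*

**Proof.** Expand $\|R\|^2$ as a sum of inner products over ordered pairs of terms. Two different record terms contribute zero. A record term paired with itself is a query of type (a). Every other pair contains an atom term, so up to sign it contributes
$$\langle\mathbf 1_IS^oX,\ \mathbf 1_JS^{o'}G\rangle=\langle\mathbf 1_{(I\cap J)-o}X,\ S^{o'-o}G\rangle,$$
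where $X$ is an atom or a translated record. This is a query of type (b). Each error is at most $\delta$ times the product of the two untruncated norms, and these products sum to at most $W^2$. ∎

### 5.3 Processing the text

At time $s+b$, the stage $[a,b)$ decides whether to *accept $s$ at length $b$*. If it accepts, it hands an expression for $R_{s,b}$ to the next stage. By convention, every position $s$ is accepted at length $0$ at time $s$, with the empty expression. The last stage supplies the output.

Fix a stage. We use the following terms.

- A *$j$-cell* is an interval $[i2^j,(i+1)2^j)$ with $i\ge0$.
- The *anchor* of an $h$-cell is its first position accepted at length $a$, if there is one.
- A position $v\ge0$ is a *candidate* if its $h$-cell has an anchor $t\le v$ and the decoder does not reject $v-t$.

Every anchor is a candidate, because $0\in B$. Candidates may be numerous, but they are not stored. The anchor and the decoder suffice to recognize them.

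At time $u$, first add the newest symbol, if any, to all incomplete records. Then, for each stage from left to right, perform these steps.

1. **Anchor.** If $u-a$ has just been accepted at length $a$ and its $h$-cell has no anchor yet, store it as the anchor, together with its expression.
2. **Open.** For each $0\le j\le h$, let $v=u-b+L_j$. If $v$ is a candidate and no level-$j$ record has been opened for its $j$-cell, open $E_{v,j}$ for that cell.
3. **Test.** If $s=u-b$ is a candidate, build an expression for $R_{s,b}$ as in Section 5.4 and compute the estimate $\tilde d$ of Lemma 8. Accept $s$ if $\tilde d\le2k$. In all other cases, reject $s$.
4. **Delete.** Delete the anchors and records of the cells that lie entirely in $[0,u-b]$. Copies held in other expressions are unaffected.

Only positions in $[u-b,u-a]$ are tested for candidacy at time $u$. If the $h$-cell of such a position $v$ has an anchor $t\le v$, that anchor has already been found and has not been deleted. So all candidacy tests can be carried out.

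For fixed $j$, the position $v$ in Step 2 runs through the nonnegative integers in order. Hence Step 2 opens $E_{v,j}$ exactly when $v$ is the first candidate in its $j$-cell.

### 5.4 The expression for a candidate

Let $s$ be a candidate with anchor $t$. The anchor's expression covers the text up to position $t+a$, and its level-$h$ record covers $[t+a,t+b)$. We cover the remaining interval $[t+b,s+b)$ with one record from each lower level.

Let $t_j$ be the first candidate in the $j$-cell containing $s$. Then
$$t=t_h\le t_{h-1}\le\dots\le t_0=s .$$
At time $s+b$, each record $E_{t_j,j}$ is complete because $t_j\le s$. It has not been deleted, because its cell contains $s$.

We have $s-t<2^h\le L$, so Lemma 6(i) gives $s\le t+a$. The following intervals, some possibly empty, therefore partition $[s,s+b)$:
$$I_*=[s,t+a),\qquad I_h=[t+a,t+b),\qquad I_j=[t_{j+1}+b,\ t_j+b)\quad(0\le j<h).$$
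Each $I_j$ lies in the interval $[t_j+b-L_j,\,t_j+b)$ covered by $E_{t_j,j}$. For $j=h$ the two intervals are equal. For $j<h$, the positions $t_j$ and $t_{j+1}$ share a $(j+1)$-cell, so $t_j-t_{j+1}<2^{j+1}=L_j$.

Applying (1) on each interval gives the exact identity
$$R_{s,b}=\mathbf 1_{I_*}\bigl(R_{t,a}+S^sG_{b,s-t}\bigr)+\sum_{j=0}^h\mathbf 1_{I_j}\bigl(E_{t_j,j}+S^sG_{b,s-t_j}\bigr).\tag{4}$$

To turn (4) into an expression, first substitute the anchor's stored expression for $R_{t,a}$. Its record terms are restricted to $I_*$, so they are disjoint from the new record terms.

It remains to expand the defects. If $L=1$, then $s=t$ and the defects vanish. Otherwise $L\le b/4$. Since $s$ and $t_j$ are candidates, the decoder represents both $s-t$ and $t_j-t$. Subtracting the two representations gives $s-t_j=z\cdot q$ with $\|z\|_1\le2\lambda^3$. Lemma 4 then writes $G_{b,s-t_j}$ as a sum of at most $4\lambda^3$ atom terms, of total weight at most $24\lambda^4\rho$. In particular,
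$$\pi_b(s-t_j)\le24\lambda^4\rho .\tag{5}$$

**Number of terms.** Identity (4) adds $h+1$ records and $h+2$ defects to the anchor's expression. So it adds at most $5\lambda^4$ terms, of which at most $\lambda$ are record terms.

**Weight.** We have $t_j+b-L_j\ge t+a\ge s$. Hence (1) applies on the whole interval covered by $E_{t_j,j}$, and there this record equals $R_{s,b}-S^sG_{b,s-t_j}$. By (5),
$$\|E_{t_j,j}\|\le\sqrt{d_b(s)}+24\lambda^4\rho .$$
The weight of the new expression therefore exceeds the weight of the anchor's expression by at most
$$\lambda\sqrt{d_b(s)}+48\lambda^5\rho .\tag{6}$$

### 5.5 Correctness

Assume $\mathcal E$. We prove by induction on $i$ that the following hold when $b$ is the right endpoint of the $i$-th stage.

- **(I1)** If $d_b(s)\le k$, then $s$ is accepted at length $b$.
- **(I2)** If $s$ is accepted at length $b$, then $d_b(s)\le4k$ and its expression has weight at most $50\,i\,\lambda^5\rho$.

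Both statements are trivial for $i=0$ and $b=0$. Consider the $i$-th stage $[a,b)$.

Let $s$ be any candidate and write $d=d_b(s)$. By (I2) for its anchor and by (6), its expression has weight
$$W\le50(i-1)\lambda^5\rho+48\lambda^5\rho+\lambda\sqrt d\ \le\ 50M\lambda^5(\rho+\sqrt d).\tag{7}$$
Lemma 8 and the choice of $\delta$ give
$$|\tilde d-d|\le\delta W^2\le5000\,\delta M^2\lambda^{10}(k+d)=\gamma(k+d).\tag{8}$$

If $s$ is accepted, then $d\le2k+\gamma(k+d)$. Since $\gamma\le1/6$, this implies $d\le4k$. Thus $\lambda\sqrt d\le2\lambda^5\rho$, and the first inequality in (7) proves (I2).

For (I1), let $s$ be any position with $d_b(s)\le k$. Then $d_a(s)\le k$, so $s$ was accepted at length $a$. Its $h$-cell therefore has an anchor $t\le s$, and $d_a(t)\le4k$ by the induction hypothesis. By (1), applied with $a$ in place of $b$,
$$S^sG_{a,s-t}=\mathbf 1_{[s,t+a)}(R_{s,a}-R_{t,a}).$$
Hence $\pi_a(s-t)\le\rho+2\rho$. Since $s-t<L$, we get $s-t\in B$, so $s$ is a candidate. By (8), $\tilde d\le k+2\gamma k\le2k$, so $s$ is accepted. This proves (I1).

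For the last stage, (I1), (I2) and (8) are the guarantees of Proposition 7.

### 5.6 Space and time

The following bounds hold for every outcome of the random choices.

At time $u$, a stage holds level-$j$ records only for the $j$-cells that meet $[u-b,\,u-b+L_j]$. Since $L_j\le2^{j+1}$, there are at most three such cells. For the same reason, the stage holds at most three anchors.

Every expression has at most $5M\lambda^4$ terms, of which at most $M\lambda$ are record terms. In total, the algorithm stores $O(M)$ expressions, $M$ decoders and $O(M^2\lambda)$ sketches. Since $|\mathcal G|=O(\lambda^3)$ and $1/\delta=O(\lambda^{14}/\varepsilon)$, each sketch takes $\tilde O(\varepsilon^{-2})$ bits.

For each symbol, the algorithm updates polylogarithmically many sketches, at a cost of $\tilde O(g\varepsilon^{-2})$ each. It also performs polylogarithmically many decoder calls, sketch copies and sketch queries, at a cost of $\tilde O(\varepsilon^{-2})$ each. This completes the proof of Proposition 7. ∎

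### 5.7 Proof of Theorem 2

Run Proposition 7 in parallel for all $k=2^i$ with $-3\le i\le\lceil\log_2(4mDU^2)\rceil$. With high probability, all $O(\log N)$ copies are correct. The largest threshold accepts every position. For a given $s$, let $k$ be the smallest threshold that accepts it.

If $k=1/8$, then $d(s)\le1/2$. Since $d(s)$ is an integer, it is zero, and we output $0$.

Otherwise, we output the estimate $\tilde d$ from threshold $k$. Threshold $k/2$ rejected $s$, so $k<2d(s)$. Hence $|\tilde d-d(s)|\le3\gamma\,d(s)=\varepsilon\,d(s)$. ∎

## 6. Proof of Theorem 1 and its consequences

**Hamming distance.** Map each symbol to the corresponding unit vector in $\mathbb Z^U$. The squared Euclidean distance is then twice the Hamming distance. Apply Theorem 2 with $g=1$.

**The case $p=2$.** Apply Theorem 2 with $D=1$.

**The case $0<p<2$.** We sample the classical Fourier embedding of $|x-y|^p$ into squared Euclidean distance. We obtain relative error $O(\varepsilon)$, so it suffices to decrease $\varepsilon$ by a constant factor beforehand. Let
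$$f(x)=\frac{2-2\cos x}{x^p},\qquad c_p=\int_0^\infty f(x)\,\frac{dx}x .$$
Since $0\le f(x)\le\min\{x^{2-p},4x^{-p}\}\le4$, the constant $c_p$ is finite. For some $A=(1/\varepsilon)^{O(1)}$, the real interval $[1/A,A]$ contributes at least $(1-\varepsilon)c_p$ to the integral.

Let $\tau=\ln(A^2U)=O(\log N)$, and draw $\theta$ with density $1/(\tau\theta)$ on $[1/(AU),A]$. For every integer $1\le\Delta<U$,
$$\mathbb E f(\theta\Delta)=\frac1\tau\int_{\Delta/(AU)}^{A\Delta}f(x)\,\frac{dx}x\in\Bigl[(1-\varepsilon)\frac{c_p}\tau,\ \frac{c_p}\tau\Bigr].$$
Draw $J=O(\varepsilon^{-2}\tau\log N)$ independent copies $\theta_1,\dots,\theta_J$. Put $D=2J$ and define
$$\phi(x)=\Bigl(\sqrt{\tfrac{\tau}{c_pJ\theta_i^{\,p}}}\;(\cos\theta_ix,\ \sin\theta_ix)\Bigr)_{i=1}^J\in\mathbb R^D .$$
For $\Delta=|x-y|\ge1$, the $i$-th pair of coordinates contributes $\frac{\tau}{c_pJ}f(\theta_i\Delta)\Delta^p$ to $\|\phi(x)-\phi(y)\|^2$. By Chernoff's inequality and a union bound, with high probability the following hold for all symbols $x,y$:

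- $\|\phi(x)-\phi(y)\|^2=(1\pm2\varepsilon)|x-y|^p$;
- each coordinate contributes at most an $O(\tau/D)$ fraction of this squared norm.

Store the $\theta_i$ to $O(\log N)$ bits, multiply $\phi$ by a sufficiently large power of $N$, and round it to integers. Up to this scaling, both properties persist with slightly larger constants. The map $\phi$ takes $\tilde O(\varepsilon^{-2})$ space and evaluation time. Theorem 2, with $N$ replaced by a power of $N$, gives the claimed space bound.

For the time bound, we make every counter depend on a single coordinate of the symbols. The counters for Lemma 3(b) already do. Queries of type (a) are made only to records, whose values are differences $\phi(x)-\phi(y)$. So every record $X$ satisfies $\|X_c\|^2=O(\tau/D)\|X\|^2$ for all $c$.

Let each sample for (a) use only one uniformly random coordinate $c$, and multiply its value by $D$. The sample remains unbiased, and its second moment is $O(H^2\tau^2\|X\|^4)$. Taking $O(\tau^2)$ times as many samples restores the guarantee. Each counter is now updated in $\tilde O(1)$ time per symbol, which gives total time $\tilde O(\varepsilon^{-2})$. This proves Theorem 1. ∎

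**Optimality.** A streaming algorithm gives a one-way protocol for the distance between two strings: Alice preprocesses her string as the pattern and sends the memory contents to Bob, who streams his string as the text.

For binary strings of length $\ell$, distinguishing Hamming distance at most $\ell/2-\sqrt\ell$ from at least $\ell/2+\sqrt\ell$ requires $\Omega(\ell)$ bits of one-way communication [Woo04, JKS08]. Take $\ell=\min\{m,\lfloor\varepsilon^{-2}\rfloor\}$ and pad both strings with zeros. This gives the known lower bound $\Omega(\min\{m,\varepsilon^{-2}\})$. It applies to all distances in Theorem 1, since they coincide on binary strings. Theorem 1 and explicit storage of the pattern and the window together match it up to logarithmic factors.

For Hamming distances up to $k$, the same argument with $\ell=\min\{k,\lfloor\varepsilon^{-2}\rfloor\}$ gives $\Omega(\min\{k,\varepsilon^{-2}\})$. Theorem 1 and the $\tilde O(k)$-space algorithm of [CKP19] together match this bound up to logarithmic factors.

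For fixed $p>2$, approximating the $\ell_p$ distance of two length-$m$ strings over a polynomial alphabet within a constant factor requires $\Omega(m^{1-2/p})$ bits of communication [BJKS04]. So the range of $p$ in Theorem 1 cannot be extended.

**Three-party communication.** The first player preprocesses the pattern, and the other two run the algorithm on their halves of the text. Each message is one memory state of $\tilde O(\varepsilon^{-2})$ bits.

## 7. What remains open

We have not optimized the logarithmic factors, and they are large. For the Hamming distance, the analysis as written gives $O(\varepsilon^{-2}\log^{40}N)$ words.

As in [CGK+20, Uzn26], our preprocessing has access to the whole pattern. The algorithms of [CKP19, SSU20] can also read the pattern in one pass. We do not know whether polylogarithmic space is achievable under that additional restriction.
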